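# The Ragsdale conjecture is false for maximal curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ragsdale conjecture, in the form that has remained open, asserts that a maximal real plane curve of degree $2k$ has at most $\frac32k(k-1)+1$ even ovals and at most that many odd ovals. We disprove both inequalities. The first examples have degree $106$, and the excess grows linearly with the degree.

## 1. Introduction

The real part of a nonsingular real plane projective curve of degree $2k$ is a union of ovals. An oval is *even* or *odd* according to the number of ovals surrounding it. Let $p$ and $n$ be the numbers of even and odd ovals. Harnack's inequality says that $p+n\le g+1$, where $g=(2k-1)(k-1)$. The curve is *maximal*, or an *M-curve*, if equality holds. Put
$$R(k)=\tfrac32k(k-1)+1 .$$

In 1906 Ragsdale [R] conjectured that $p\le R(k)$ and $n\le R(k)-1$. Petrovsky [P] later proposed the bounds $p,n\le R(k)$. Viro [V1] showed that the weaker bound on $n$ is needed, by constructing M-curves with $n=R(k)$. Itenberg [I] disproved both bounds. His examples were improved by Haas [H1], by Itenberg, and finally by Brugallé [B], who reached the optimal asymptotic value $\frac74k^2$. None of these counterexamples is maximal, and the following case remained open (see [IV], [B], [BBR]).

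**Ragsdale conjecture for M-curves.** *Every M-curve of degree $2k$ satisfies $p\le R(k)$ and $n\le R(k)$. Equivalently, $|p-n|\le k^2$.*

The best previous result is due to Haas [H2]. He classified the maximal curves obtained by unimodular combinatorial patchworking (see also [BBR]) and proved that they satisfy $p\le R(k)$ and $n\le R(k)+3$. Demory [D] recently showed that non-unimodular triangulations give no further isotopy types of M-curves of even degree.

**Theorem.** *Let $r\ge1$ and $q\ge0$ be integers, and let $k=17r+3q+36$.*

*(a) There is a nonsingular real algebraic M-curve of degree $2k$ in $\mathbb{RP}^2$ with $p=R(k)+4r$.*

*(b) If $k$ is odd, there is also one with $n=R(k)+4r-1$.*

For $k=53$ we have $R(k)=4135$, and we obtain M-curves of degree $106$ with $(p,n)=(4139,1322)$ and $(p,n)=(1323,4138)$. Every $k\ge85$ has the required form with $q\le16$, so that $r\ge(k-84)/17$. Thus no additive constant repairs either inequality. We do not claim that degree $106$ is minimal.

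The curves in (a) are also branch curves of maximal real double planes $Y$ with $b_1(\mathbb RY;\mathbb Z/2)=2p=h^{1,1}(Y)+8r$.

**Outline.** We work near a $k$-fold conic, as in Hilbert's construction, and glue three pieces $U$, $L$ and $I$.

- The piece $U$ contains a variant of Brugallé's trigonal curve [B]. As in his work, gluing it to a second trigonal curve $L$ along an axis gives a chain of odd ovals, each surrounding two even ovals. This chain produces the excess.
- We choose $L$ reducible, with components that are disjoint in the region where it is used.
- The piece $I$ closes up the other two without losing a component. It is a Harnack patchwork with one zone twisted in the sense of Haas.

The Newton polygons of the three pieces do not fit in a triangle of the required size, so patchworking alone would give too high a degree. Section 4 shows that a change of coordinates and a small correction reduce the degree to $2k$.

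## 2. Preliminaries

### 2.1. Patchworking

A real polynomial $F(x,y)$ is *nondegenerate* if $F$ and its truncations to the edges of its Newton polygon define nonsingular curves in $(\mathbb C^*)^2$. An edge truncation is a monomial times a polynomial in one variable. Each of its real roots gives two *ends* of the curve $\{F=0\}\subset(\mathbb R^*)^2$, lying in different quadrants. When all the roots are real and have the same sign, we match them, in order of absolute value, with the primitive segments of the edge.

**Viro's theorem** [V2]. *Let a convex lattice polygon be subdivided into lattice polygons which are the domains of linearity of a convex function $\omega$. Suppose that the restriction of $\sum c_{ij}x^iy^j$ to each cell is nondegenerate and has that cell as its Newton polygon. Then $\sum c_{ij}\tau^{\omega(i,j)}x^iy^j$ is nondegenerate for small $\tau>0$. Its curve in $(\mathbb R^*)^2$, together with its signs on the complement, is obtained from those of the cells by joining corresponding ends along interior edges, in each quadrant.*

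The bound on $\tau$ is locally uniform in the coefficients $c_{ij}$, since the proof uses only the convergence of the rescaled polynomials to the cell polynomials. A subdivision by noncrossing chords always comes from a convex function, which can be chosen to vanish on any given cell.

### 2.2. Harnack polynomials

The *Harnack sign* of a lattice point $(i,j)$ is $(-1)^{i(j+1)}$. The point is *even* if $i$ and $j$ are both even. Assign a quadrant to each lattice point as follows.

| $(i,j)\bmod 2$ | $(0,0)$ | $(1,0)$ | $(0,1)$ | $(1,1)$ |
|---|---|---|---|---|
| signs of $(x,y)$ | $(+,-)$ | $(+,+)$ | $(-,-)$ | $(-,+)$ |

Call a nondegenerate polynomial $F$ with Newton polygon $\Delta$ a *Harnack polynomial* if the following hold.

- Its coefficients have Harnack signs, and its edge truncations have only real roots.
- Its curve in $(\mathbb R^*)^2$ has one component for each lattice point $v\in\Delta$, lying in the quadrant of $v$.
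- If $v$ is on the boundary, this component is an arc joining ends that belong to the two primitive boundary segments at $v$.
- If $v$ is interior, the component is an empty oval. Inside it, $F>0$ exactly when $v$ is even.

A convex unimodular triangulation with Harnack signs gives a Harnack polynomial [IV]. Indeed, in each quadrant the monomials of the indicated parity have one sign and all other monomials have the opposite sign. Adjacent vertices have different parities, so the patchworked curve encircles each vertex of the indicated parity. Likewise, a patchwork of Harnack polynomials is Harnack.

**Lemma 1.** *Let $E$ be an edge of a convex lattice polygon $\Delta$. Any polynomial supported on $E$ with Harnack signs and simple real roots is the truncation of a Harnack polynomial with Newton polygon $\Delta$. If $\Delta$ is a triangle of lattice height one over $E$, the coefficient at the opposite vertex can be any number with the Harnack sign.*

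*Proof.* In the height-one case, the curve is the graph of a polynomial in suitable monomial coordinates. The polynomials under consideration are all nondegenerate and form a connected family. This family contains the patchworks of the unimodular triangulation of $\Delta$, so all its members are Harnack.

In general, $\Delta$ has a convex triangulation consisting of one height-one triangle on $E$ and of unimodular triangles. To see this, use induction on the number of lattice points off $E$. Remove a vertex not on $E$, triangulate the convex hull of the remaining lattice points, and join the removed vertex to the primitive boundary segments visible from it. Now patchwork, with $\omega=0$ on $E$. ∎

### 2.3. Curves near a conic

Put $D_j=4(k-j)$. Let $\mathcal P$ be the set of real polynomials
$$f=\sum_{j=0}^kf_j(x)y^j,\qquad \deg f_j\le D_j,\quad f_k>0 .$$
The charts $(x,y)$ and $(x',y')=(1/x,\,y/x^4)$ form an open cylinder $Z$ fibred over $\mathbb{RP}^1$. It has an upper end $y\to+\infty$ and a lower end $y\to-\infty$. Since $x^{-4k}f$ is a polynomial in $(x',y')$, the zero set and the sign of $f$ are defined on all of $Z$.

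**Lemma 2.** *Suppose that $f\in\mathcal P$ has no singular zero in $Z$. Identify $Z$ with a tubular neighbourhood of a conic in $\mathbb{RP}^2$, with either end facing outwards. Then $\{f=0\}$ is isotopic to the real part of a nonsingular curve of degree $2k$.*

*Proof.* Let $Q=X_0X_2-X_1^2$. Choose forms $F_j$ of degree $2(k-j)$ with $F_j(1,x,x^2)=f_j(x)$, and put $F=\sum_j\varepsilon^{k-j}F_jQ^j$. Since $F_k$ is a nonzero constant, the real zeros of $F$ are within $O(|\varepsilon|)$ of the conic $Q=0$. As $\varepsilon\to0$,
$$\varepsilon^{-k}F(1,x,x^2+\varepsilon y)\to f(x,y),$$
and similarly in the second chart. This gives the isotopy. The sign of $\varepsilon$ determines which end faces outwards. A small generic perturbation removes any nonreal singular points. ∎

## 3. The three pieces

Fix $r,q,k$ as in the Theorem and put
$$\nu=4r+6,\qquad \ell=2q+1,\qquad s=3\nu+\ell+6 .$$
Then $\nu$ is even, $s$ is odd, and $4k=17\nu+6\ell+36$. Define
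$$(a_0,\dots,a_7)=(7s-6,\ 6s-4,\ 5s-2,\ 4s,\ 3s,\ 2s,\ s,\ 0),$$
and $a_j=0$ for $j>7$. The numbers $d_j=D_j-a_j$ satisfy
$$d_0=-4\nu-\ell,\qquad d_1=-\nu,\qquad d_2=2\nu+\ell,\qquad d_3=5\nu+2\ell. \tag{1}$$

Put $v_j=(a_j,j)$. The points $v_0,\dots,v_3$ are collinear, and so are $v_3,\dots,v_7$. For $1\le j\le7$, we write $j^+$ and $j^-$ for the ends belonging to $[v_{j-1},v_j]$ with $x>0$ and $x<0$ respectively. They will lie in the quadrants $(+,+)$ and $(-,-)$.

### 3.1. The upper piece

Let $W$ be the set of lattice points $(i,j)$ with $4\le j<k$ and $i<D_j$ such that
$$i\ge 3s+2\nu\ \text{ if } j=4,\qquad i\ge 2s+\nu\ \text{ if } j=5,\qquad i>a_j\ \text{ if } j\ge6 .$$

**Lemma 3.** *There is a nondegenerate polynomial $U=\sum_{j=3}^kh_j(x)y^j$, whose Newton polygon has vertices $v_3,(D_3,3),(0,k),v_7$, with the following properties.*

1. *We have $h_3=x^{4s}bS$. Here $b$ is monic of degree $\nu$ with simple positive roots, and $S$ has degree $4\nu+2\ell$, simple negative roots, and $S(0)>0$. Moreover $h_4<0$ at the roots of $b$, and $h_4>0$ at the roots of $S$.*
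2. *On the three other edges, the truncations have Harnack signs and simple real roots.*
3. *The real curve $U/y^3=0$ contains:*
   - *an arc from $6^+$ to $7^+$ that crosses $y=0$ at the roots of $b$, in order;*
   - *an arc starting at $4^-$ that crosses $y=0$ at the roots of $S$, in order;*
   - *arcs $4^+5^+$ and $5^-6^-$, and $3\nu-2$ ovals, with $U<0$ on their inner sides;*
   - *one further oval for each point of $W$, with $U>0$ inside exactly for the even points.*

   *In the first two items, each subarc between consecutive crossings leaves both of its endpoints over the interval between them.*

*The polynomials $h_3,\dots,h_6$ can be kept fixed while the coefficient at $v_7$ takes any sufficiently small positive value.*

*Proof.* Let $b_0$ be monic of degree $\nu$ with simple positive roots. Let $S_0$ be a small positive multiple of a monic polynomial of degree $2\nu$ with simple negative roots. Then $b_0^2-4S_0$ has two simple real roots near each root of $b_0$, and $b_0^2>4|S_0|$ for $x\le0$. For small $\varepsilon>0$, put
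$$A=-x^{7s}Y^3\big[(Y-b_0)(Y^2-b_0Y+S_0)+\varepsilon Y\big],\qquad Y=y/x^s .$$
Its Newton triangle has vertices $v_3$, $(4s+3\nu,3)$, $v_6$. On both slanted edges, the truncation has Harnack signs and three distinct positive roots. Label the corresponding branches $4,5,6$ by increasing $Y$, both as $x\to0$ and as $|x|\to\infty$.

First take $\varepsilon=0$.

For $x>0$, branch $6$ is the graph $Y=b_0$. The quadratic factor has no real roots over a small interval around each root of $b_0$. Outside these intervals its roots lie strictly between $0$ and $b_0$. It therefore gives $\nu-1$ ovals, and at each of $x=0$ and $x=+\infty$ an arc joining branches $4$ and $5$.

For $x<0$, the smaller root of the quadratic is branch $4$. It crosses $Y=0$ at the roots of $S_0$. The larger root crosses $Y=b_0$ transversally at the same $2\nu$ values of $x$.

The term $\varepsilon Y$ smooths these nodes into $2\nu-1$ ovals, and at each of $x=0$ and $x=-\infty$ an arc joining branches $5$ and $6$. Thus $A$ is nondegenerate. It is negative on the inner side of all these ovals and arcs.

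By Lemma 1, choose a Harnack polynomial $B$ on the quadrilateral
$$(4s+3\nu,3),\quad (D_3,3),\quad (D_6,6),\quad v_6$$
that agrees with $A$ on their common edge. Patchwork $A$ and $B$, with $\omega=0$ on the triangle of $A$. This defines $h_3,\dots,h_6$, and property 1 holds. In fact $h_4>0$ for all $x<0$.

By Lemma 1 again, extend $h_6y^6$ to a Harnack polynomial $T$ on the quadrilateral $v_6,(D_6,6),(0,k),v_7$. Patchwork along row $6$, with $\omega=\max(j-6,0)$, to obtain $U$. This gives property 2 and the last assertion of the lemma.

It remains to follow the arcs of $B$ and $T$.

- Their arcs at $v_6$ lie in $(+,+)$ and continue branch $6$ of $A$ to the end $7^+$.
- The arcs of $B$ at $(3s+2\nu,4)$ and $(2s+\nu,5)$ close the two arcs of $A$ at $|x|=\infty$ into ovals. Every other point of $W$ gives an oval of the Harnack part.
- The arcs of $B$ at the points $(i,3)$ continue branch $4$ through the remaining negative roots of $h_3$. On the interval belonging to such an arc, $h_3$ has the sign of $x^i$, and on the arc $y$ has the opposite sign. Near a root of $h_3$ we have $y\approx-h_3/h_4$ with $h_4>0$. So the arc leaves its endpoints over that interval.

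This proves property 3. ∎

### 3.2. The lower piece

Keep $b$ and $S$ from Lemma 3. Near the roots of $b$, let $\sqrt S$ denote the positive square root. By interpolation, choose real polynomials $u_0$ and $P_0$ with
$$u_0\equiv 1/\sqrt S\pmod b,\qquad u_0(0)=0,\qquad\deg u_0\le\nu,$$
$$P_0\equiv2\sqrt S\pmod{b^2},\qquad\deg P_0<2\nu .$$
Choose $x_1<\dots<x_\ell$ larger than all roots of $b$. For a large constant $\lambda>0$ and a small constant $c\ge0$, put
$$P_1=\prod_{i=1}^{\ell}(1-x/x_i),\qquad P=P_0-\lambda b^2P_1,\qquad u=u_0+cb .$$
The polynomial $P$ has degree $2\nu+\ell$ and positive leading coefficient. Define
$$\Lambda(x,w)=bS\,z^3+P\,z^2+\frac zb,\qquad z=w-\frac ub . \tag{2}$$

This is a polynomial in $x$ and $w$. Indeed, with $\zeta=bw-u$ we have $\Lambda=\zeta H$, where
$$b^2H=S\zeta^2+P\zeta+1=(\sqrt S\,\zeta+1)^2+(P-2\sqrt S)\,\zeta ,$$
and the right side vanishes to second order at each root of $b$. Put
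$$L(x,y)=x^{7s-6}\Lambda(x,y/x^{s-2})=h_3y^3+h_2y^2+h_1y+h_0 .$$
The leading coefficient is the polynomial $h_3$ of Lemma 3, and $x^{a_j}$ divides $h_j$ for every $j$.

**Lemma 4.** *For large $\lambda$ the following hold, independently of $c$.*

1. *The discriminant of $H$ in $w$ has only simple real roots. It is negative exactly on $\nu+\ell$ short intervals, called gaps, one near each root of $bP_1$.*
2. *Outside the gaps, $P$ has the sign of $-P_1$.*
3. *At every nonzero root of $h_3$ we have $h_2h_4>0$.*

*Proof.* The discriminant is $(P^2-4S)/b^2$ and has degree $2\nu+2\ell$. After division by $\lambda^2$ it tends to $b^2P_1^2$. So it has exactly two roots near each root of $bP_1$, and no others.

At a root of $b$ it equals $4\sqrt S\,(O(1)-\lambda P_1)$, which is negative. Near each $x_i$ the polynomial $P$ has a real zero, and there the discriminant equals $-4S/b^2<0$. This proves assertion 1.

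All real zeros of $P$ are near roots of $bP_1$. They are therefore positive and lie in gaps. Since $P/\lambda\to-b^2P_1$, assertion 2 follows.

Finally, $h_2=x^{5s-2}(P-3Su)$. The factor $P-3Su$ equals $-\sqrt S<0$ at the roots of $b$, and equals $P<0$ at the roots of $S$. Since $5s-2$ is odd, assertion 3 follows from Lemma 3. ∎

Fix such a $\lambda$. For $x\ne0$ the two components of $L=0$ are nonsingular and disjoint. They look as follows.

- *Branch 1* is the graph $w=u/b$. It has poles exactly at the roots of $b$.
- For $x<0$, the curve $H=0$ consists of a finite *branch 2* and a *branch 3* with poles at the roots of $S$. They are given by
$$\zeta=\frac{2}{-P+\sqrt{P^2-4S}}\qquad\text{and}\qquad \zeta=\frac{-P+\sqrt{P^2-4S}}{2S}.$$
- For $x>0$, the curve $H=0$ consists of an arc $2^+3^+$ and of $\nu+\ell-1$ ovals between consecutive gaps. On their inner sides $H<0$ and $\zeta$ has the sign of $-P$, so $L$ has the sign of $P$. This sign is positive for exactly $q$ ovals, those over $(x_1,x_2),\dots,(x_{\ell-2},x_{\ell-1})$.

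At $x=0$ the three roots satisfy $c=w_1<w_2<w_3$.

### 3.3. The inner piece

**Lemma 5.** *For a suitable small $c>0$ and a suitable small coefficient of $U$ at $v_7$, there is a nondegenerate polynomial $I=\sum c_{ij}x^iy^j$ with the following properties.*

1. *Its Newton polygon $\Delta$ has vertices $(0,0),v_0,v_3,v_7$. It agrees with $L$ on $[v_0,v_3]$ and with $U$ on $[v_3,v_7]$.*
2. *The noncompact components of $\{I=0\}\subset\mathbb R^2$ are seven arcs, joining the ends*
$$2^+3^+,\quad4^+5^+,\quad1^+6^+,\qquad3^-4^-,\quad5^-6^-,\quad2^-7^-,\qquad1^-7^+ .$$
3. *It has one empty oval for each interior lattice point of $\Delta$. The number of these ovals with $I>0$ inside exceeds the number of even interior points by $5$.*

*Proof.* The primitive chords $[v_1,v_6]$ and $[v_0,v_7]$ cut $\Delta$ into
$$\Delta_1=\operatorname{conv}(v_1,v_3,v_6),\quad\Delta_2=\operatorname{conv}(v_0,v_1,v_6,v_7),\quad\Delta_3=\operatorname{conv}((0,0),v_0,v_7).$$
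The shear $(i,j)\mapsto(i-(7-j)s,\,j)$ sends $v_0,v_1,v_3,v_6,v_7$ to
$$(-6,0),\quad(-4,1),\quad(0,3),\quad(0,6),\quad(0,7).$$
In these coordinates, the interior lattice points of $\Delta_2$ are $(j-6,j)$ for $1\le j\le5$. In the original coordinates all five have odd abscissa, so none is even.

*The cell $\Delta_1$.* Take $c=0$ for now. The truncations of $L$ to $[v_1,v_3]$ and of $U$ to $[v_3,v_6]$ have Harnack signs and simple real roots. The interior point $v_3-(1,0)$ has lattice height one over both edges. Subdivide $\Delta_1$ into three triangles at this point. Lemma 1 gives Harnack polynomials on the two height-one triangles. The third triangle has primitive edges, and a Harnack polynomial on it can be rescaled to match the three vertex coefficients. Patchworking, with $\omega=0$ on $\partial\Delta_1$, gives a Harnack polynomial $I_1$ with the two prescribed truncations.

*The other cells.* On $\Delta_2$ take $I_2=-J(-x,-y)$, where $J$ is Harnack. Each vertex of $\Delta_2$ has odd coordinate sum, so $I_2$ and $J$ have the same vertex coefficients. On $\Delta_3$ take a Harnack polynomial $I_3$. After positive rescalings, the three polynomials agree on the chords.

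*The truncations.* Patchwork these polynomials with $\omega=0$ on $\Delta_1$. The resulting coefficient at $v_7$ is small and positive, and we choose $U$ to have this coefficient. The coefficient at $v_0$ is small and negative. Changing $c$ translates $\Lambda$ in $w$, so we can choose a small $c>0$ for which $L$ has this coefficient at $v_0$.

This choice changes the coefficients of $L$ at $v_1$ and $v_2$ by factors $1+o(1)$. We make the same changes in the patchwork, as the local uniformity in Viro's theorem allows. The result is $I$, and property 1 holds.

*The arcs.* In $\Delta_1$, the arcs at $v_2,\dots,v_5$ are $2^+3^+$, $3^-4^-$, $4^+5^+$ and $5^-6^-$. The arcs at $v_6$ and $v_1$ join $6^+$ and $2^-$ to the chord $[v_1,v_6]$.

In $\Delta_2$ the quadrants are reversed. Its arc at $v_1$ lies in $(+,+)$ and continues $6^+$ to $1^+$. Its arc at $v_6$ lies in $(-,-)$ and continues $2^-$ to $7^-$. Its arcs at $v_0$ and $v_7$ join $1^-$ and $7^+$ to the two ends on the chord $[v_0,v_7]$.

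The arcs of $\Delta_3$ join up across the coordinate axes into a single arc connecting these two ends. This proves property 2.

Finally, $I_2>0$ inside the five ovals of $\Delta_2$, since $J<0$ inside its ovals. This proves property 3. ∎

From now on $U$, $L$ and $I$ are fixed.

## 4. Gluing in the correct degree

By (1) we have $a_0>D_0$ and $a_1>D_1$. So $L$ and $I$ contain monomials that are not allowed in $\mathcal P$.

For $L$ alone, a change of coordinates removes them. Let $\xi_0$ be the polynomial part of $x^{s-2}u/b$, which has degree at most $s-2$. By (2),
$$L(x,y+\xi_0)=x^{4s}bS\,\tilde y^3+x^{5s-2}P\,\tilde y^2+\frac{x^{6s-4}}b\,\tilde y,\qquad\tilde y=y+O(1/x)\quad(x\to\infty). \tag{3}$$
By (1), the three coefficients on the right have degrees $D_3$, $D_2$ and $D_1$. Hence the coefficient of $y^j$ in the polynomial $L(x,y+\xi_0)$ has degree at most $D_j$.

The next proposition shows that these degree bounds can be kept when all three pieces are glued. Put $e_j=\max(3-j,0)$.

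**Proposition 6.** *For small real $t$ there are real polynomials $f_0,\dots,f_k,\xi$ in $x$, depending continuously on $t$, with $\deg f_j\le D_j$ and $\deg\xi\le s-2$, such that the following holds. Write*
$$f=\sum_jt^{2e_j}f_jy^j,\qquad G(x,y)=f(x,y-t^2\xi)=\sum_jt^{2e_j}g_jy^j .$$
*Then*
$$g_j\equiv\sum_{i<a_j}c_{ij}\,t^{a_j-i}x^i\pmod{x^{a_j}}\qquad(0\le j\le6). \tag{4}$$
*At $t=0$ we have $\xi=\xi_0$ and $g_j=h_j$ for all $j$.*

*Proof.* Explicitly,
$$g_j=\sum_{i\ge j}\binom ij\,t^{2(\max(i,3)-\max(j,3))}f_i\,(-\xi)^{i-j}.$$
So (4) is a finite system of polynomial equations in $t$ and in the coefficients of the $f_j$ and of $\xi$. At $t=0$ we have
$$g_j=f_j\quad(j\ge3),\qquad\sum_{j\le3}g_jy^j=\sum_{j\le3}f_j\,(y-\xi)^j .$$
By (3), a solution at $t=0$ is given by
$$\xi=\xi_0,\qquad f_j=h_j\ \ (j\ge3),\qquad \sum_{j\le3}f_jy^j=L(x,y+\xi_0).$$
By the implicit function theorem, it suffices to show that the differential of the system with respect to $(f_j,\xi)$ is surjective at this solution.

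For $3\le j\le6$ we have $a_j\le D_j$, so varying $f_j$ takes care of the $j$-th congruence. At $t=0$ these four congruences do not involve $f_0,f_1,f_2$ or $\xi$. It remains to prove that the elements
$$x^i(y-\xi_0)^j\quad(0\le j\le2,\ 0\le i\le D_j),\qquad x^i\,\partial_yL\quad(0\le i\le s-2) \tag{5}$$
span the space $\bigoplus_{j=0}^2\big(\mathbb R[x]/(x^{a_j})\big)\,y^j$.

Every linear functional on this space has the form $\operatorname{Res}_{x=0}\circ\,\alpha$, where $\alpha$ is $\mathbb R(x)$-linear and
$$\alpha(y^j)=\alpha_j/x^{a_j},\qquad\alpha_j\in\mathbb R[x]\quad(j=0,1,2).$$
Suppose that such a functional annihilates the elements (5). We show that it is zero.

Changing $\alpha_j$ by a multiple of $x^{a_j}$ does not change the functional. Doing this for $j=0,1,2$ in turn, we may assume that each Laurent polynomial $\alpha((y-\xi_0)^j)$ contains only negative powers of $x$. The first family in (5) then gives
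$$\alpha((y-\xi_0)^j)=O(x^{-D_j-2})\qquad(x\to\infty).$$

Recall that $w=y/x^{s-2}$ and $z=w-u/b$, so that $x^{s-2}z=y-\xi_0+O(1/x)$. Put $\beta_j=\alpha(x^{7s-6}z^j)$. Since $a_j=7s-6-(s-2)j$ for $j\le2$, we obtain
$$\beta_0=\alpha_0,\qquad\beta_1=\alpha_1-\frac ub\alpha_0,\qquad\beta_2=\alpha_2-\frac{2u}b\alpha_1+\frac{u^2}{b^2}\alpha_0,$$
and $\beta_j=O(x^{-d_j-2})$. By (1), this means
$$\beta_0=O(x^{4\nu+\ell-2}),\qquad\beta_1=O(x^{\nu-2}),\qquad\beta_2=O(x^{-2\nu-\ell-2}). \tag{6}$$

Next, by (2),
$$\alpha(\partial_yL)=x^{2-s}\big(3bS\beta_2+2P\beta_1+\beta_0/b\big).$$
The bracket is a polynomial, because $\partial_w\Lambda$ is one. The second family in (5) therefore shows that $\alpha(\partial_yL)$ is itself a polynomial. By (6) it is $O(x^{-6})$, so it vanishes:
$$3bS\beta_2+2P\beta_1+\beta_0/b=0 . \tag{7}$$

The polynomial $b^2\beta_2$ tends to zero at infinity by (6), so $\beta_2=0$. It follows that $b$ divides $u^2\alpha_0$. As $u$ and $b$ are coprime, $b$ divides $\alpha_0$, and so $\beta_1$ is a polynomial.

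Equation (7) now gives $\alpha_0/b=-2P\beta_1$. Therefore
$$0=b\beta_2=b\alpha_2-2u\beta_1-u^2\alpha_0/b=b\alpha_2+2u(uP-1)\beta_1 .$$
By construction $uP\equiv2\pmod b$, so $b$ divides $\beta_1$. But $\deg\beta_1\le\nu-2<\deg b$. Hence $\beta_1=0$, then $\beta_0=0$, and so $\alpha=0$. ∎

Fix a small $t>0$. The polynomial $f$ belongs to $\mathcal P$. Over $x\in\mathbb R$, its curve differs from that of $G$ by a translation in each vertical line.

**Proposition 7.** *The real curve $\{f=0\}\subset Z$ is nonsingular. With its signs, it is obtained from the curves of $I$, $L$ and $U$ by the following rules.*

1. *Each end $j^\pm$ of $I$ is joined to the end $j^\pm$ of $L$ if $j\le3$, and of $U$ if $j\ge4$.*
2. *At each nonzero root $x_0$ of $h_3$, consider the branch of $U$ through $(x_0,0)$ and the branch of $L$ with a pole at $x_0$. Their left halves are joined to each other, and so are their right halves. Between two joined halves, $f$ has the sign of $-h_4(x_0)$.*
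3. *The curve crosses the fibre $x=\infty$ transversally at $k$ real points. The highest of them lies on branch 1 of $L$.*

*Proof.* Fix a large $M$ and a small $\delta>0$, and let $t\to0$. We consider three ranges of $x$.

*The range $|x|\le Mt$.* For $j\le7$ we have $2e_j+a_j+sj=7s$. So (4) and Lemma 5 give
$$t^{-7s}G(tX,t^sY)\to I(X,Y).$$
This describes seven of the $k$ roots in $y$. The other $k-7$ roots tend to the nonzero roots of $U(0,y)$, which are real and simple.

*The range $Mt\le|x|\le\delta$.* By (4), $g_j(x)/x^{a_j}$ differs from the value of $h_j/x^{a_j}$ at $0$ by $O(1/M)+O(\delta)+o(1)$. Consider $G$ in turn in the variables $y/(t^2x^{s-2})$, $y/x^s$ and $y$. After division by a monomial, it is close respectively to $\Lambda(0,\cdot)$, to the truncation of $U$ on $[v_3,v_7]$, and to $U(0,\cdot)$.

These three polynomials have $3$, $4$ and $k-7$ nonzero roots, all real and simple. Hence all $k$ roots of $G$ are real and distinct throughout this range. This proves rule 1.

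*The range $|x|\ge\delta$.* We have $G\to U$ and $t^{-6}G(x,t^2y)\to L$. Over bounded intervals, these two limits describe the whole curve, except where $t^2\ll|y|\ll1$ and $x$ is near a root $x_0$ of $h_3$.

There, put $\hat y=t^2/y$. Then
$$G/y^3=g_3+g_4\,y+g_2\,\hat y+O(y^2)+O(\hat y^2).$$
Since $x_0$ is a simple root of $h_3$, the equation $G=0$ can be solved for $x$. So the curve is locally parametrized by the hyperbola $y\hat y=t^2$.

Thus a half-branch $y\approx-h_3/h_4$ of $U$ is joined to the half-branch $\hat y\approx-h_3/h_2$ of $L$ having the same sign. Since $h_2h_4>0$ at $x_0$, they lie on the same side of $x_0$. Between them the term $h_3y^3$ dominates, and it has the sign of $-h_4$. This proves rule 2.

Near $x=\infty$ we use $f$ in the second chart of $Z$. On the fibre at infinity, $k-3$ roots tend to the roots of the corresponding edge truncation of $U$. These are simple, and they are negative because the Harnack sign of each $(D_j,j)$ is positive.

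By (3), the other three roots, divided by $t^2$, tend to the roots of
$$y'\,(S_\infty y'^2+P_\infty y'+1),$$
where $S_\infty,P_\infty>0$ are the leading coefficients of $S$ and $P$. By Lemma 4, $P_\infty^2>4S_\infty$. So there are two distinct negative roots, together with the root $0$, which belongs to branch 1. This proves rule 3. ∎

## 5. Counting the ovals

Call an oval of $\{f=0\}$ *positive* if $f>0$ along its inner side. Put
$$m=\tfrac12(k-1)(k-2),\qquad\text{so that}\qquad g+1-m=R(k).$$

### 5.1. Ovals that avoid the fibre at infinity

Proposition 7 gives five disjoint families of such ovals.

**(i) The ovals indexed by $W$ and by the interior lattice points of $\Delta$.** Compare these points with the interior lattice points of the triangle $(0,0),(4k,0),(0,k)$. That triangle has $g$ interior points, of which $m$ are even. In rows $j\ge7$ the two sets agree. In rows $1,\dots,6$ our set has fewer points, by
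$$d_1=-\nu,\quad d_2=2\nu+\ell,\quad d_3=5\nu+2\ell,\quad2\nu,\quad\nu,\quad1$$
respectively. These numbers add up to $9\nu+3\ell+1$.

The missing even points number $(d_2-1)/2=\nu+q$ in row $2$, and $\nu$ in row $4$. None is missing in row $6$. By Lemmas 3 and 5, the family contains $m-(2\nu+q)+5$ positive ovals.

**(ii) The other ovals of $U$.** These are the $3\nu-2$ ovals of Lemma 3, together with the arcs $4^+5^+$ and $5^-6^-$ of $U$, closed by the arcs of $I$ with the same ends. None is positive.

**(iii) The ovals of $L$.** These are the $\nu+\ell-1$ ovals of $H=0$, together with the arc $2^+3^+$ of $L$, closed by that of $I$. Exactly $q$ are positive.

**(iv) The ovals formed by branches 3 and 4.** By rule 2, there is one oval between any two consecutive roots of $S$. One more is closed by the arc $3^-4^-$ of $I$. The inner side of each is the side between the two branches. Since $h_4>0$ at the roots of $S$, none is positive.

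**(v) The ovals formed by branches 1 and 6.** In the same way, there is one oval between any two consecutive roots of $b$, and one more is closed by the arc $1^+6^+$ of $I$. Since $h_4<0$ at the roots of $b$, all are positive.

| family | number of ovals | number of positive ovals |
|---|---|---|
| (i) | $g-9\nu-3\ell-1$ | $m-2\nu-q+5$ |
| (ii) | $3\nu$ | $0$ |
| (iii) | $\nu+\ell$ | $q$ |
| (iv) | $4\nu+2\ell$ | $0$ |
| (v) | $\nu$ | $\nu$ |
| total | $g-1$ | $m-\nu+5=m-4r-1$ |

### 5.2. The two remaining components

Start at the end $1^-$ and follow the arc $1^-7^+$ of $I$. Continue along the arc of $U$ from $7^+$ to the largest root of $b$. By rule 2, the curve turns there onto branch 1 of $L$ and runs to $x=+\infty$. It returns along branch 1 over $x<0$ to the end $1^-$.

This is a component $\Gamma$ that meets the fibre at infinity only at the highest of its $k$ points. The other $k-1$ points lie on at least one further component.

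So the curve has at least $g+1$ components. By Lemma 2 and Harnack's inequality, it has exactly $g+1$. Hence **both plane curves given by Lemma 2 are M-curves of degree $2k$**. It also follows that the other $k-1$ points at infinity lie on a single component $\Gamma'$.

### 5.3. Proof of the Theorem

The ovals of §5.1 bound discs in $Z$, so their inner sides are the same in both embeddings of $Z$.

(a) Let the upper end of $Z$ face outwards. Then $f>0$ in the outermost region, so the odd ovals are exactly the positive ones. Descend along the fibre at infinity. We first enter $\Gamma$, where $f$ becomes negative, and then enter $\Gamma'$, where $f$ becomes positive. Thus $\Gamma$ is even and $\Gamma'$ is odd. Therefore
$$n=(m-4r-1)+1=m-4r,\qquad p=g+1-n=R(k)+4r .$$

(b) Let $k$ be odd, and let the lower end of $Z$ face outwards. Then $f<0$ in the outermost region, so the even ovals are exactly the positive ones. Ascend along the fibre at infinity. The first crossing enters $\Gamma'$, and the last crossing enters $\Gamma$. At both crossings $f$ becomes positive, so both ovals are even. Therefore
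$$p=(m-4r-1)+2=m-4r+1,\qquad n=g+1-p=R(k)+4r-1 .\qquad∎$$

**Remark.** In (a) the count gives $p-n=k^2+2(\nu-6)$. The degree relation $4k=17\nu+6\ell+36$, with $\ell$ odd, forces $\nu\equiv2\pmod4$. This agrees with the Gudkov–Rokhlin congruence $p-n\equiv k^2\pmod8$, which the proof does not use.
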